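\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cU}{\mathcal{U}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Kan's example on the projective plane]{Intermingled basins of full measure: Kan's example on the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The elementary Desboves maps form a family of holomorphic endomorphisms of the complex projective plane in which Kan's mechanism for intermingled basins occurs. Each has a superattracting fixed point, an invariant line and an invariant elliptic curve. We prove, for every map in the family, that Lebesgue almost every orbit converges to one of these three sets. The basin of either curve has positive volume if and only if its transverse Lyapunov exponent is negative, as conjectured by Bonifant, Dabija and Milnor. This determines the likely limit set, the physical measures, and the parameters for which the Julia set has positive volume.
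\end{abstract}

\maketitle

\section{Introduction}

Several attractors of one map can compete for the same region of state space. Following Milnor \cite{Mi}, a metric attractor is one whose basin has positive Lebesgue measure, and the likely limit set is the smallest closed set containing the $\omega$-limit set of almost every point. Kan \cite{Ka} studied the skew product
\[
(u,x)\mapsto\big(3u \bmod 1,\; x+\varepsilon\cos(2\pi u)\,x(1-x)\big)
\]
on a cylinder. Both boundary circles are metric attractors, and their basins are intermingled: each meets every open set in positive measure. Together the two basins have full measure.

Fakhari, Homburg and van Strien \cite{FHS} let $x$ range over the Riemann sphere and found three intermingled basins. They ask whether these basins have full measure, and they make conjectures on the Fatou and Julia sets of typical fibers. The difficulty is that the base no longer dominates the fiber maps, and that periodic fibers carry additional attractors.

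We answer these questions for the version of Kan's example in which the forcing is holomorphic too, so that the whole system is an endomorphism of $\PP^2=\PP^2(\C)$. For $b\in\C\setminus\{0\}$ consider the \emph{elementary Desboves map}
\begin{equation}\label{e:D}
D_b(x:y:z)=\big(-x(x^3+2z^3)\;:\;y\big(z^3-x^3+b(x^3+y^3+z^3)\big)\;:\;z(2x^3+z^3)\big).
\end{equation}
It fixes the superattracting point $o=(0:1:0)$, and it leaves invariant the line $\ell=\{y=0\}$ and the Fermat curve $\cC=\{x^3+y^3+z^3=0\}$. Its Fatou set is the basin of $o$, which is dense. For suitable $b$, Bonifant, Dabija and Milnor \cite[Section~6]{BDM} showed that $\ell$ and $\cC$ are metric attractors whose basins are intermingled inside the Julia set. We will see that $D_b$ is a quotient of the skew product
\begin{equation}\label{e:F}
F(u,\zeta)=\big(-2u,f_u(\zeta)\big),\qquad f_u(\zeta)=\zeta+b\,\rho(u)\,\zeta(1-\zeta^3),
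\end{equation}
in which $u$ lies in a complex torus and an elliptic function $\rho$ takes the place of the cosine.

Theorem~\ref{t:main} describes almost every orbit of $D_b$, for every $b\neq0$. Almost every orbit converges to $o$, to $\ell$ or to $\cC$, so there are no other metric attractors. Each of the two curves attracts positive volume exactly when its transverse Lyapunov exponent is negative. This criterion is conjectured for invariant curves in \cite[Section~2]{BDM}, where the case of a positive exponent is singled out as difficult. We prove it for the family \eqref{e:D}, including the case of exponent zero. The theorem also gives the counterparts for \eqref{e:F} of the three conjectures in \cite[Section~3]{FHS}. It makes no statement about forcing by circle maps.

\begin{remark}
The exponents have a closed form (Appendix~\ref{s:lyap}). For real $b$ with $0<|b|\le 1/3$ both are negative, so the nowhere dense Julia set has positive volume and is filled, up to a null set, by two intermingled basins. For $|b|\ge3$ the Julia set has zero volume. No parameter is stable: by Bianchi and Taflin \cite{BT}, the bifurcation locus of the family is all of $\C\setminus\{0\}$.
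\end{remark}

The proof uses no domination. Rescaling at a typical point of the Julia set produces entire curves contained in the Julia set, and a stationary measure on such curves with nonpositive fiber exponent. The main step is to show that every ergodic stationary measure is carried by an algebraic curve. One fixed fiber is expanded faster than the base. This forces an entire curve either to satisfy a linear equation at each point of a lattice, or to take values in a countable set. We treat the first alternative by Fourier analysis and the second by counting intersections. An estimate of the exponent then leaves only $\ell$ and $\cC$.

We list the earlier work on which we draw. The family goes back to Bonifant and Dabija \cite{BD}. That a negative exponent gives a basin of positive volume is proved in \cite{BDM} for elementary maps, and by Taflin \cite{Ta} for general invariant elliptic curves. Our stationary measures play the role of Gibbs $u$-states \cite[Chapter~11]{BDV}. The constraint on the slope of a curve is an instance of Dujardin's Fatou directions \cite{Du}. Lemma~\ref{l:exp} is known for the Julia set of a single polynomial \cite{LPS}, and Lemma~\ref{l:herman} is in the spirit of Herman's subharmonicity argument \cite{He}. Lemma~\ref{l:iso} uses products of multipliers along connecting orbits, as in \cite[Section~2]{FHS}. We rely on the theorem of Lin and Wang \cite{LW}, reproved in \cite{BE}, that \emph{the Green function of a flat torus has at most five critical points}.

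\section{Kan's example on the projective plane}

Let $\omega=e^{2\pi i/3}$, $\Lambda=\Z[\omega]$ and $T=\C/\Lambda$. Integrals over $T$ and over parallelograms are averages. The letter $C$ denotes constants that may depend on $b$.

Parametrize $\cC$ by $u\in\C/\sqrt{-3}\,\Lambda$, with origin at the flex $(1:0:-1)$. On $\cC$ the map $D_b$ is the tangent process $u\mapsto-2u$, see \cite[Sections~3 and~4]{BDM}. The automorphism $y\mapsto\omega y$ is a rotation of order three about the origin, so $\cC\cap\ell$ corresponds to $\Lambda$. The translations by $\Lambda$ are the maps $(x:y:z)\mapsto(\omega^jx:y:\omega^{-j}z)$. Hence
\[
\rho=\frac{z^3+x^3}{z^3-x^3}
\]
is a function on $T$. It has a triple zero at $0$ and simple poles at the half periods $h_1,h_2,h_3$. So it is a multiple of $1/\wp'$. In particular $\rho$ is odd, $\rho(\omega u)=\rho(u)$, and $\rho(u)=\kappa u^3+O(u^9)$ with $\kappa\ne0$. The map $\Pi(u,\zeta)=(x(u):\zeta\,y(u):z(u))$ satisfies $D_b\circ\Pi=\Pi\circ F$.

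Near $u=0$ we use the fiber coordinate $s=u\zeta$, in which $f_u$ becomes
\begin{equation}\label{e:s}
s\mapsto-2s\,(1+b\rho(u))+2b\,\rho(u)u^{-3}s^4 .
\end{equation}
This chart turns the state space into the line bundle over $T$ whose local sections are the meromorphic functions with at most a simple pole at $0$ and no other poles. On this bundle $F$ is holomorphic, and it is a polynomial of degree exactly four in every fiber, also over the half periods. The pull-back of the bundle to $\cC$ is mapped by $\Pi$, with finite fibers, onto $\PP^2\setminus\{o\}$.

Let $g$ be the Green function of $T$. It has mean zero, $g(u)-\ln|u|$ is smooth near $0$, and $\Delta g$ is constant away from $0$. Then $\|\zeta\|_u=|\zeta|e^{g(u)}$ is a smooth norm on the bundle. The escape rate $G=\lim4^{-n}\ln^+\|F^n\|$ is continuous, is subharmonic on fibers, and satisfies
\[
G\circ F=4G,\qquad \big|G-\ln^+\|\cdot\|\big|\le C.
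\]
The set $K=\{G=0\}$ of points with bounded orbits corresponds to the complement of the basin of $o$. This is the Julia set of $D_b$, see \cite{BD,BT}.

Write $F^n(u,\zeta)=((-2)^nu,f_u^n(\zeta))$. Throughout, $c$ is one of the common fixed points $0,1,\omega,\omega^2$ of the maps $f_u$. The point $0$ corresponds to $\ell$ and the other three to $\cC$. With
\[
\lambda(\beta)=\int_T\ln|1+\beta\rho(u)|\,du=\lambda(-\beta),
\]
the exponent $\lambda_c=\int_T\ln|f_u'(c)|\,du$ equals $\lambda(b)$ for $c=0$ and $\lambda(3b)$ for $c^3=1$. These are the transverse exponents of $\ell$ and $\cC$. Let $W^s_u(c)$ be the set of $\zeta$ with $\|f^n_u(\zeta)-c\|\to0$, and let $W^s_u(\infty)$ be the complement of $K$ in the fiber over $u$. The first lemma is standard.

\begin{lemma}\label{l:loc}
If $\lambda_c<0$, then for almost every $u$ the set $W^s_u(c)$ is open and contains $c$.
\end{lemma}

\begin{proof}
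Within distance $\delta$ of $c$, the fiber derivative has norm at most $A(u)+C\delta$, where $A(u)=|f_u'(c)|e^{g(-2u)-g(u)}$ is continuous. Choose $\delta$ with $\int\ln(A+C\delta)<0$. For almost every $u$ the products of $A+C\delta$ along the orbit of $u$ tend to zero. A point whose orbit eventually stays $\delta/2$-close to $c$ then has a neighborhood in its fiber that shrinks under iteration.
\end{proof}

A \emph{section} is a meromorphic function on $\C$ whose poles are simple and lie in $\Lambda$. Let $\cS$ be the space of sections, with locally uniform convergence in the norm $\|\cdot\|_u$. For every section $Y$, the function $\ln\|Y(u)\|_u+C|u|^2$ is subharmonic. A \emph{leaf} is a section whose graph lies in $K$. The set $\cH$ of leaves is compact. It is invariant under the operators
\[
(\Gamma Y)(-2u)=f_u(Y(u)),\qquad(\tau_pY)(u)=Y(u+p)\quad(p\in\Lambda),
\]
which satisfy $\Gamma\tau_p=\tau_{-2p}\Gamma$.

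Fix $\vartheta$ with $\vartheta^3=-2b\kappa$, and expand a section at $0$ as
\[
Y(t)=\frac{r(Y)}{\vartheta t}+\sigma(Y)+O(t),\qquad w(Y)=r(Y)^3 .
\]
We call $\sigma(Y)$ the \emph{slope} of $Y$. With $P(r)=-2r-r^4$ one computes
\begin{equation}\label{e:jet}
r(\Gamma Y)=P(r(Y)),\qquad\sigma(\Gamma Y)=(1+2w(Y))\,\sigma(Y),\qquad f_u'(Y(u))\big|_{u=0}=1+2w(Y).
\end{equation}
The polynomial $P$ does not depend on $b$. For a leaf $Y$, the point $r(Y)$ lies in the filled Julia set $K(P)$. The following lemma is proved in Appendix~\ref{s:P}.

\begin{lemma}\label{l:P}
The critical points of $P$ escape, so $K(P)$ is totally disconnected. Let $r\in K(P)$ and $w_j=P^j(r)^3$. Then $\operatorname{Re}w_j\le1/3$ and $|1+2w_j|>2/3$. If no $w_j$ is zero, then $\prod_{j<n}|1+2w_j|\to\infty$.
\end{lemma}

Slopes of leaves are uniformly bounded. So \eqref{e:jet} gives, for every leaf $Y$,
\begin{equation}\label{e:alt}
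\sigma(Y)=0\qquad\text{or}\qquad P^n(r(Y))=0\ \text{ for some }n.
\end{equation}

We now turn typical orbits into a random walk on $\cS$. Let $Q=[0,1]+[0,1]\omega$. Then $(-2)^nQ$ is tiled by translates $Q+p$, where $p$ runs through a $2^n\times2^n$ box $I_n\subset\Lambda$. For $u\in Q$ put $u_0=u$ and $u_{n+1}=-2u_n-p_{n+1}\in Q$, with $p_{n+1}\in I_1$. If $u$ is uniformly distributed, the digits $p_n$ are independent and uniform, and $u_n$ is uniform and independent of $p_1,\dots,p_n$. Put $\Gamma_p=\tau_p\Gamma$. Given $(u,\zeta)\in Q\times\C$, let $Y_0$ be the constant section $\zeta$ and let $Y_{n+1}=\Gamma_{p_{n+1}}Y_n$. Then
\[
Y_n(t)=f^n_{u'}(\zeta)\quad\text{with }u'=u+\frac{t-u_n}{(-2)^n},\qquad\text{and so}\qquad Y_n(u_n)=f_u^n(\zeta).
\]

\begin{lemma}\label{l:limit}
For almost every $(u,\zeta)\in K$ the sequence $(Y_n)$ is relatively compact in $\cS$, and all its limit points are leaves.
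\end{lemma}

\begin{proof}
Fix $\zeta$ and put $\gamma(u)=G(u,\zeta)\ge0$. The function $4^{-n}\ln^+\|F^n(u,\zeta)\|+C|u|^2$ is subharmonic, with $C$ independent of $n$. Hence so is $\gamma+C|u|^2$. Almost every zero $u$ of $\gamma$ is a density point of $\{\gamma=0\}$ at which the Riesz measure has finite upper density. Fix such a $u$.

By Jensen's formula, the nonnegative subharmonic function $\gamma(u+t)+C|t|^2$ has mean $O(R^2)$ on the circle $|t|=R$. It is therefore $O(|t|^2)$. Now let $|t|\le R$ and $\epsilon>0$, and average over the disc of radius $\epsilon R$ about $u+t$. As $u$ is a density point, this gives $\gamma(u+t)\le o(R^2)+C\epsilon^2R^2$. So $\gamma(u+t)=o(|t|^2)$, and
\[
G(t,Y_n(t))=4^n\gamma\big(u+(t-u_n)/(-2)^n\big)\to0
\]
locally uniformly in $t$. The lemma follows from Montel's theorem and the continuity of $G$.
\end{proof}

\begin{lemma}\label{l:exp}
For almost every $(u,\zeta)\in K$ we have $\limsup\frac1n\ln|(f_u^n)'(\zeta)|\le0$.
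\end{lemma}

\begin{proof}
Let $\zeta$ be a density point of $K$ in its fiber, and let $M(R)$ be the maximum of $G(u,\cdot)$ on the disc of radius $R$ about $\zeta$. The submean inequality gives $M(R/2)\le o(1)M(R)$ as $R\to0$. So $M(R)=O(R^N)$ for every $N$. Hence $\|F^n\|$ is bounded on the disc of radius $4^{-n/N}$, uniformly in $n$. Cauchy's estimate gives $|(f^n_u)'(\zeta)|\,e^{g(u_n)}=O(4^{n/N})$. Finally $g(u_n)=o(n)$ for almost every $u$, since $g$ is integrable.
\end{proof}

A probability measure $m$ on $\cH$ is \emph{stationary} if $m=\frac14\sum_{p\in I_1}(\Gamma_p)_*m$, and \emph{ergodic} if it is extremal among stationary measures. Its \emph{exponent} is $\int\phi\,dm$, where
\[
\phi(Y)=\int_Q\ln|f_u'(Y(u))|\,du .
\]

\begin{lemma}\label{l:stat}
For almost every $(u,\zeta)\in K$, the set of limit points of $(Y_n)$ supports an ergodic stationary measure with nonpositive exponent.
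\end{lemma}

\begin{proof}
The function $f_u'(Y(u))=1+b\rho(u)(1-4Y(u)^3)$ is holomorphic apart from simple poles at the half periods. By Lemma~\ref{l:P} there is a neighborhood $\cU$ of $\cH$ on which $|1+2w|\ge1/2$, and on which the sections are uniformly bounded near $Q$. By \eqref{e:jet}, the map $Y\mapsto\ln|f_u'(Y(u))|$ is continuous from $\cU$ to $L^2(Q)$, and its range is relatively compact.

Fix $\zeta$. Let $X_k=\ln|f_{u_k}'(Y_k(u_k))|-\phi(Y_k)$ if $Y_k\in\cU$, and $X_k=0$ otherwise. Then $X_k$ has conditional mean zero given the first $k$ digits. By compactness, $X_k$ is within $\epsilon_j$ in $L^2$ of a function of the first $k+j$ digits, where $\epsilon_j\to0$ uniformly in $k$. So $|\E X_kX_{k+j}|\le C\epsilon_j$. Hence $\frac1n\sum_{k<n}X_k\to0$ in $L^2$, and almost surely along a subsequence. With Lemmas~\ref{l:limit} and~\ref{l:exp}, this shows that for almost every $(u,\zeta)\in K$
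\[
\liminf_{n\to\infty}\frac1n\sum_{k<n,\ Y_k\in\cU}\phi(Y_k)\le0 .
\]
By the law of large numbers for bounded martingale differences, almost surely every limit of the measures $\frac1n\sum_{k<n}\delta_{Y_k}$ is stationary (Breiman's argument \cite{Br}). So one such limit has nonpositive exponent. Take a suitable ergodic component.
\end{proof}

We come to the main result. The canonical measures on $\cC$ and $\ell$ are Haar measure on $\cC$ and its projection from $o$ to $\ell$.

\begin{theorem}\label{t:main}
Let $b\in\C\setminus\{0\}$.
\begin{enumerate}
\item Lebesgue almost every orbit of $D_b$ converges to $o$, or converges to $\ell$ or $\cC$ and is equidistributed with respect to the canonical measure of that curve.
\item The basin of $\ell$ has positive volume if and only if $\lambda(b)<0$. The basin of $\cC$ has positive volume if and only if $\lambda(3b)<0$. So the likely limit set consists of $o$ and the curves with negative exponent, and the Julia set has positive volume if and only if $\min\{\lambda(b),\lambda(3b)\}<0$.
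\item For almost every $u$, the Fatou set of the sequence $F^n$ on the fiber over $u$ is the union of $W^s_u(\infty)$ and the sets $W^s_u(c)$ with $\lambda_c<0$. The Julia set of this sequence is disconnected and has zero area.
\end{enumerate}
\end{theorem}

The theorem rests on three lemmas. The first is proved in Section~\ref{s:rigid}, the other two in Section~\ref{s:near}.

\begin{lemma}\label{l:rigid}
An ergodic stationary measure with nonpositive exponent is the Dirac mass at one of the constant leaves $0,1,\omega,\omega^2$.
\end{lemma}

\begin{lemma}\label{l:iso}
If $\lambda_c\ne\ln2$, then the constant leaf $c$ is an isolated point of $\cH$.
\end{lemma}

\begin{lemma}\label{l:zero}
If $\lambda_c=0$, then the set of $(u,\zeta)$ with $Y_n\to c$ has measure zero.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take a typical point of $K$. By Lemmas~\ref{l:stat} and~\ref{l:rigid}, some $c$ with $\lambda_c\le0$ is a limit point of $(Y_n)$. By Lemma~\ref{l:iso} there is a closed neighborhood $V$ of $c$ in $\cS$ with $V\cap\cH=\{c\}$. Choose a neighborhood $V'\subset V$ of $c$ that is mapped into $V$ by all $\Gamma_p$, $p\in I_1$. By Lemma~\ref{l:limit}, for large $n$ the relation $Y_n\in V$ implies $Y_n\in V'$, and hence $Y_{n+1}\in V$. So $Y_n\to c$, and $\lambda_c<0$ by Lemma~\ref{l:zero}. In particular $\zeta\in W^s_u(c)$.

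Almost every orbit of $u\mapsto-2u$ is equidistributed on $\cC$. This proves (1), and it shows that a typical orbit converges only to a curve with negative exponent. Together with Lemma~\ref{l:loc} this gives (2).

By Fubini's theorem and Lemma~\ref{l:loc}, for almost every $u$ the sets listed in (3) are open and their union has full area. They lie in the Fatou set, so the Julia set has zero area. Every Fatou component meets one of them, and is contained in it by the identity theorem.

Finally, choose a Jordan domain $U\supset K(P)$ whose closure contains no critical value of $P$. For $u$ near $0$, the slice of $K$ over $u$ lies in four disjoint preimages of $U$ and meets each of them. For almost every $u$, the slice over $u$ is a polynomial preimage of such a slice. So it is disconnected, and so is its boundary, which is the Julia set.
\end{proof}

\section{Stationary measures}\label{s:rigid}

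A stationary measure satisfies
\begin{equation}\label{e:stat}
m=4^{-n}\sum_{p\in I_n}(\tau_p\Gamma^n)_*m\qquad\text{for all }n.
\end{equation}
The boxes $I_n$ are almost invariant under a fixed translation, so $m$ is invariant under every $\tau_p$. Its support is invariant under all $\tau_p$ and under $\Gamma$.

For each nontrivial unitary character $\chi$ of $\Lambda$ there is a unique section $\Phi_\chi$ with $\tau_p\Phi_\chi=\chi(p)\Phi_\chi$ and residue $1$ at $0$. It depends smoothly on $\chi$. It has one zero $s(\chi)$ in $T$, and $\chi\mapsto s(\chi)$ is a bijection onto $T\setminus\{0\}$. We have $\ln|\Phi_\chi(t)|=g(t-s(\chi))-g(t)+\mathrm{const}$. Hence the slope $Z(\chi)=\sigma(\Phi_\chi)$ equals $2\partial g(-s(\chi))$, and $Z$ has at most five zeros by the theorem of Lin and Wang.

Five zeros are visible. For the three characters $\chi_1,\chi_2,\chi_3$ of order two, $\Phi_{\chi_i}$ is odd. So it has slope zero and vanishes at a half period. The sections $x/y$ and $z/y$ belong to the two nontrivial characters of $\Lambda/\sqrt{-3}\,\Lambda$. They have slope zero, because a rotation about $0$ multiplies them by a cube root of unity different from $1$.

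\begin{lemma}\label{l:fourier}
Let $Y$ be a leaf with $\sigma(\tau_pY)=0$ for all $p\in\Lambda$. Then
\[
Y=A_++A_-+B_1+B_2+B_3,
\]
where $A_+$, $A_-$ and $B_i$ are constant multiples of $x/y$, $z/y$ and $\Phi_{\chi_i}$.
\end{lemma}

\begin{proof}
The residues $r_p$ of $Y$ form a bounded sequence on $\Lambda$. Let $\varphi$ be a smooth function on the dual torus that vanishes near the trivial character, and put $\Psi=\int\varphi(\chi)\Phi_\chi\,d\chi$. The translates $\tau_p\Psi$ decay faster than any power of $|p|$, and $\Psi$ has slope $\int\varphi Z\chi(p)\,d\chi$ at $p$. Apply the residue theorem to $Y\Psi$ on large parallelograms. As $Y$ has zero slopes, we get
\[
\sum_{p\in\Lambda}r_p\int\varphi(\chi)Z(\chi)\chi(p)\,d\chi=0 .
\]
So the distribution $\sum_pr_p\chi(p)$ is supported on the trivial character and the five zeros of $Z$. Since $(r_p)$ is bounded, it is periodic under $2\sqrt{-3}\,\Lambda$ and involves only these characters and their inverses, which are the same six.

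For $p\in2\sqrt{-3}\,\Lambda$ the function $\tau_pY-Y$ is entire and bounded with slope zero, so it vanishes. Decompose $Y$ under the finite group $\Lambda/2\sqrt{-3}\,\Lambda$. A component that does not belong to one of the five zeros of $Z$ has no poles and has slope zero. So it vanishes.
\end{proof}

\begin{lemma}\label{l:herman}
Let $O$ be a finite orbit of leaves under the translations $\tau_p$. Then
\[
\frac1{\#O}\sum_{Y\in O}\phi(Y)\ \ge\ \frac1{\#O}\sum_{Y\in O}\ln|2+4w(Y)|-\frac34\ln3 .
\]
\end{lemma}

\begin{proof}
Let $N=\#O$ and let $\bar\phi$ be the left hand side. The product of $f_u'(Y(u))$ over $Y\in O$ is an elliptic function on $T$. Its divisor is $\sum_{j=1}^{3N}[z_j]-N\sum_i[h_i]$ for certain points $z_j$. So
\[
\frac1N\sum_{Y\in O}\ln|f_u'(Y(u))|=\bar\phi+\frac1N\sum_jg(u-z_j)-\sum_ig(u-h_i).
\]
Put $u=0$ and use \eqref{e:jet}. By Lemma~\ref{l:green} we have $\sum_ig(h_i)=\ln2$ and $\max g=\frac14\ln3$.
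\end{proof}

\begin{lemma}\label{l:sym}
Let $Y$ be a leaf with $\Gamma^nY=Y$ for some $n\ge1$. If $r(Y)=0$, then $\Gamma Y=Y$ and $Y(\omega t)=Y(t)$. If $r(Y)\ne0$, then $Y(\omega t)=\omega^{-1}Y(t)$.
\end{lemma}

\begin{proof}
Suppose $r(Y)=0$. The sections $Y(t)$, $Y(\omega t)$ and $\Gamma Y(t)$ are fixed by $\Gamma^n$ and have the same finite value at $0$. If two of them differed at order $k\ge1$, then $\Gamma^n$ would multiply the leading coefficient of the difference by $(-2)^{-kn}\neq1$. So they coincide.

Suppose $r=r(Y)\ne0$, and put $s(t)=tY(t)$. The map \eqref{e:s} is invariant under $u\mapsto\omega u$. So $s(\omega t)$ is also fixed by $\Gamma^n$. If it differs from $s(t)$ at order $k\ge1$, the same comparison gives $(P^n)'(r)=(-2)^{kn}$, that is,
\[
\prod_{j<n}(1+2w_j)=(-2)^{(k-1)n},\qquad w_j=P^j(r)^3.
\]
Periodic points of $P$ are algebraic integers, so the left hand side is congruent to $1$ modulo $2$. Hence $k=1$ and the product equals $1$. This contradicts Lemma~\ref{l:P}.
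\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:rigid}]
Let $m$ be ergodic and stationary. We show that either $m=\delta_c$ for some $c$, or $m$ has positive exponent.

\medskip\noindent\emph{Case 1: $\sigma=0$ almost surely.}
Let $Y$ be in the support of $m$. Lemma~\ref{l:fourier} applies to $Y$ and to $\Gamma Y$. So $f_u(Y(u))=\Gamma Y(-2u)$ is periodic under $\sqrt{-3}\,\Lambda$. The translates of $Y$ by this lattice are therefore roots of one equation
\[
\zeta^4-R\,\zeta+S=0,\qquad R=1+\frac1{b\rho}.
\]
With $A=A_++A_-$, these translates are $A\pm B_1\pm B_2\pm B_3$, with an even number of minus signs.

If at least two of the $B_i$ are nonzero, the four translates are distinct. Vieta's formulas give $A=0$ and $8B_1B_2B_3=R$. This is impossible, as $R=1$ at the half periods.

If exactly one of them, say $B$, is nonzero, the two roots $A\pm B$ give $4A(A^2+B^2)=R$. Both $B^2$ and $R$ are $\Lambda$-periodic. Taking the components that belong to the two characters of order three, we find $A_\pm(3A_+A_-+B^2)=0$. As $A\neq0$, it follows that $B^2$ is a nonzero multiple of $xz/y^2$. This is impossible too, because $xz$ does not vanish at the half periods, where $x^3=z^3$.

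So $Y$ corresponds to a line $y=\mu x+\nu z$. In the same way $\Gamma Y$ corresponds to a line $y=\mu'x+\nu'z$. By \eqref{e:D},
\[
(\mu x+\nu z)\big((b-1)x^3+(b+1)z^3+b(\mu x+\nu z)^3\big)=-\mu'x(x^3+2z^3)+\nu'z(2x^3+z^3).
\]
The coefficient of $x^2z^2$ gives $\mu\nu=0$. If $\mu\ne0$, the other coefficients give $\nu'=0$ and $2b\mu^3=3-b$. If $\nu\ne0$, they give $\mu'=0$ and $2b\nu^3=-3-b$. So the support of $m$ is finite.

If the support contains $0$, then $m=\delta_0$ by ergodicity. Otherwise $\Gamma$ preserves $\mu^3$ and $\nu^3$ on the support, so that $w(\Gamma Y)=w(Y)\ne0$ there. By \eqref{e:jet} this means $(2+w)^3=-1$. Then $|2+4w|\ge\sqrt{28}>3^{3/4}$, and Lemma~\ref{l:herman} shows that the exponent is positive.

\medskip\noindent\emph{Case 2: $\sigma\ne0$ with positive probability.}
By \eqref{e:alt} there is $r_*\in\C$ with $\epsilon=m\{r=r_*\}>0$. We first show that $m$ has an atom.

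Suppose it has none. Two independent leaves $Y,Y'$ with law $m$ are then almost surely distinct. By Jensen's formula the section $Y-Y'$ has at most $CR^2$ zeros in $|t|\le R$ for large $R$, with $C$ independent of the pair. By translation invariance, the expected number of zeros in a period parallelogram is finite. So if $\pi(v)$ is the probability that $Y$ and $Y'$ meet in the fiber over $v$, then
\begin{equation}\label{e:sum}
\sum_{v\in T}\pi(v)<\infty .
\end{equation}

Let $V_n=2^{-n}\Lambda/\Lambda$. For $v\in V_n$, let $\epsilon_v$ be the probability that $F^n$ maps the value of $Y$ at $v$ to the point $r_*$ of the fiber over $0$. By \eqref{e:stat} we have $\sum_{v\in V_n}\epsilon_v=4^n\epsilon$. At most $4^n$ points over $v$ are mapped to $r_*$, so $\pi(v)\ge4^{-n}\epsilon_v^2$. For fixed $k$ and large $n$, the Cauchy--Schwarz inequality gives
\[
\sum_{v\in V_n\setminus V_k}\pi(v)\ge4^{-2n}(4^n\epsilon-4^k)^2\longrightarrow\epsilon^2\qquad(n\to\infty).
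\]
As $k$ is arbitrary, this contradicts \eqref{e:sum}.

The atomic part of $m$ is stationary, so $m$ is purely atomic. Each atom has a finite orbit under translations. The map $\Gamma$ acts on the countable set of these orbits and preserves the induced probability measure. By ergodicity, $m$ is carried by one cycle of orbits, which is a finite set. Iterate an atom with nonzero slope under $\Gamma$. By \eqref{e:alt} we reach a periodic atom $Y\neq0$ with $r(Y)=0$. Lemma~\ref{l:sym} gives $\Gamma Y=Y$ and $Y(\omega t)=Y(t)$. So $m$ is uniform on the translates of $Y$, and $\Lambda_Y=\{p\in\Lambda:\tau_pY=Y\}$ is a nonzero ideal of $\Z[\omega]$. Since $2$ is prime in $\Z[\omega]$, either $\Lambda_Y\subset2\Lambda$ or $\Lambda_Y$ has odd index.

Suppose $\Lambda_Y\subset2\Lambda$. The translates of $Y$ fall into groups of four, indexed by the cosets of $\frac12\Lambda_Y$, and the leaves in one group have the same image under $\Gamma$. They are therefore the four roots of a quartic equation, and their values $r$ are the four roots of $P(r)=r'$ for some $r'\in K(P)$. The product of $|2+4w|=|P'(r)|$ over a group is the modulus of the discriminant,
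\[
|256\,r'^3-432|\ge432-256/3>27,
\]
by Lemma~\ref{l:P}. So the exponent is positive by Lemma~\ref{l:herman}.

Suppose the index is odd. Then $p\mapsto-2p$ permutes $\Lambda/\Lambda_Y$, so every $\tau_pY$ is periodic under $\Gamma$. By Lemma~\ref{l:sym}, the rotation by $2\pi/3$ about $p\in\Lambda$ multiplies $Y$ by $\omega^{-1}$ if $p$ is a pole, and by $1$ if it is not. The rotations about the three vertices of an equilateral triangle, taken in suitable order, compose to the identity. So in each elementary triangle of $\Lambda$, either all vertices are poles or none is. As $0$ is not a pole, $Y$ has no poles and is constant. Now $\Gamma Y=Y$ gives $Y\in\{1,\omega,\omega^2\}$.
\end{proof}

\section{Dynamics near the invariant curves}\label{s:near}

Fix $c$. Write $a(u)=f_u'(c)=1+\beta\rho(u)$, where $\beta\ne0$, and write sections as $Y=c+\eta$. The zeros of $a$ form one orbit of the rotation, so they are at most three points of $T$, all of the same order. For $k\ge2$ there are at least twelve points of order $2^k$. Hence we can fix $p_*\in\Lambda\setminus2\Lambda$ such that no point $p_*/(-2)^k$ is a zero of $a$. For the same reason, the points whose orbits reach $0\in T$ without meeting a zero of $a$ are dense.

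\begin{proof}[Proof of Lemma~\ref{l:iso}]
The linearization of $\Gamma$ at $c$ has the eigenvector
\[
\xi(t)=\frac1t\prod_{k\ge1}a\big(t/(-2)^k\big),\qquad a(t)\xi(t)=-2\,\xi(-2t).
\]
It is a section. Let $\xi_p$ be its residue at $p$. Then $\xi_0=1$ and $\xi_{p_*}\ne0$.

Choose $\delta$ so small that $|a-1|\le1/2$ on $|t|\le\delta$. Put $s(t)=t\eta(t)$ and $\varepsilon=\sup_{|t|\le\delta}|s|$. On this disc $\Gamma$ acts by
\[
s_1(-2t)=-2s(t)\big(a(t)+O(|s(t)|)\big).
\]
Suppose $M=2^n|s(0)|+\varepsilon$ is small. For $|t|\le2^{-n}\delta$ we have $|s(t)-s(0)|\le2^{1-n}\varepsilon$. By induction $|s_k((-2)^kt)|\le C2^{k-n}M$ for $k\le n$, so the error terms sum to $O(M)$. Hence, on $|t|\le\delta$,
\[
\Gamma^nY-c=\big((-2)^ns(0)+O(\varepsilon)\big)\big(1+O(M+2^{-n})\big)\,\xi .
\]
A fixed number of further iterates carries this estimate to any given disc. For a sequence $Y_j\to c$ we conclude:
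\begin{itemize}
\item[(i)] if $s_j(0)=0$, then $\Gamma^nY_j\to c$ uniformly in $n$;
\item[(ii)] if $s_j(0)\ne0$ and $2^{n_j}|s_j(0)|$ is comparable to $\sqrt{\varepsilon_j}$, then $(\Gamma^{n_j}Y_j-c)/((-2)^{n_j}s_j(0))\to\xi$ in $\cS$.
\end{itemize}

Assume that $c$ is a limit of leaves $Y_j\ne c$. We claim that they can be chosen with $r(Y_j)\ne0$. Suppose $r(Y_j)=0$, and pick $n_j$ with $\eta_j(p_*/(-2)^{n_j})\ne0$. Over the points $p_*/(-2)^k$, the fiber maps are injective on a neighborhood of $c$ of uniform size. By (i), the leaves $\tau_{p_*}\Gamma^{n_j}Y_j$ tend to $c$ and have $r\ne0$ for large $j$. This proves the claim.

Let $\Sigma\subset\C^*$ be the set of all nonzero limits of $(-2)^{k_j}r(Y_j)$, where $k_j\in\Z$ and $Y_j\to c$ in $\cH$. This set is nonempty, closed in $\C^*$, and invariant under $(-2)^{\Z}$. The Poincar\'e function $\lim_kP^k(\,\cdot/(-2)^k)$ maps $\Sigma$ into $K(P)$. So $\Sigma$ contains no arc. Applying (ii) and translating by $p$, we see that $\xi_p\Sigma\subset\Sigma$ whenever $\xi_p\ne0$. The closed semigroup generated by these residues in the compact torus $\C^*/(-2)^{\Z}$ is a group. It contains no circle, so it is finite. Thus the nonzero $\xi_p$ lie in a discrete subgroup of $\C^*$.

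The function $H(t)=\xi(p_*+t)/\xi(t)$ is holomorphic near $0$, with $H(0)=\xi_{p_*}$. The functional equation of $\xi$ and the periodicity of $a$ give
\[
\xi\big((-2)^np_*+t\big)=\xi(t)\,H\big(t/(-2)^n\big).
\]
Taking residues at $t=p_*$, we see that $H(p_*/(-2)^n)$ lies in the discrete subgroup for large $n$. So $H$ is constant, and $\tau_{p_*}\xi=\xi_{p_*}\xi$. Since $\xi(\omega t)=\omega^{-1}\xi(t)$, translation by $\omega p_*$ or by $\omega^2p_*$ multiplies $\xi$ by the same factor. As $1+\omega+\omega^2=0$, this factor is a cube root of unity. So $|\xi|$ is periodic under $p_*\Lambda$. Averaging the logarithm of $|a(t)\xi(t)|=2|\xi(-2t)|$ gives $\lambda_c=\ln2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:zero}]
For $Y=c+\eta$ with $\eta\ne0$, put $v_Y=\ln\|\eta\|$ and $L(Y)=\int_Qv_Y$. Then
\[
v_{\Gamma Y}(-2u)=v_Y(u)+k_Y(u).
\]
Locally, $k_Y$ is a fixed smooth function plus the logarithm of the modulus of a holomorphic function that depends polynomially on $\eta$. For $\eta=0$ we get $k_c=\ln|a(u)|+g(-2u)-g(u)$. This function has mean zero, is smooth off the zeros of $a$, and has $k_c(0)=\ln2$.

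Let $B=\{|t|\le4\}$, and suppose $\varepsilon=\sup_B\|\eta\|$ is small. The zeros of $a$ have multiplicity at most three. Factoring out zeros, we find
\begin{equation}\label{e:k}
\int_Q|k_Y-k_c|\le C\varepsilon^{1/3},\qquad\int_Q|\nabla k_Y|\le C,\qquad\sup_B\|\Gamma_pY-c\|\le C\varepsilon\quad(p\in I_1).
\end{equation}
Let $\mathcal N$ be the set of $Y\neq c$ with $v_Y\le0$ on $2B$. The Riesz decomposition and Harnack's inequality give $\theta>0$ such that on $\mathcal N$
\[
\sup_Bv_Y\le C+\theta L(Y),\qquad\int_Q|\nabla v_Y|\le C(1+|L(Y)|).
\]
Start the random walk at $Y_0=Y\in\mathcal N$, with $L=L(Y)$ very negative. For $j\le2\log_2|L|$ we have $\sup_B\|Y_j-c\|\le e^{\theta L/2}$. Since $\E L(Y_{j+1})-\E L(Y_j)=\E\int_Qk_{Y_j}$, it follows that
\begin{equation}\label{e:drift}
|\E L(Y_j)-L|\le Cj\,e^{\theta L/6}.
\end{equation}

We claim that if $|L|$ is large, some word of digits of length $j\le2\log_2|L|$ gives $|L(Y_j)-L|\ge1$. Suppose this fails for a sequence of sections with $L\to-\infty$. By \eqref{e:k},
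\[
\E\int_Q|\nabla v_{Y_{j+1}}|\le\frac12\,\E\int_Q|\nabla v_{Y_j}|+C .
\]
So some word of length $\lceil\log_2|L|\rceil$ leads to a section $\tilde Y$ with $\int_Q|\nabla v_{\tilde Y}|\le C$. Along a subsequence, $v_{\tilde Y}-L(\tilde Y)$ converges in $L^1(Q)$. By the submean inequality and Montel's theorem, the limit is $\ln\|\eta_\infty\|$ for a nonzero holomorphic function $\eta_\infty$ on the interior of $Q$.

Now extend the word by any fixed word of length $j$ and pass to the limit. We find that the mean of
\[
\ln\|\eta_\infty(u)\|_u+\sum_{i<j}k_c\big((-2)^iu\big)
\]
over the set of $u\in Q$ whose digits begin with that word has modulus at most $2$. Choose an interior point $u_*$ with $\eta_\infty(u_*)\neq0$ whose orbit reaches $0\in T$ without meeting a zero of $a$. On the cells that contain $u_*$, these means are $j\ln2+O(1)$. This contradiction proves the claim.

Let $j=j(Y)$ be a length given by the claim. The word has probability at least $|L|^{-4}$. Put $\Psi(x)=x+e^{\theta x/7}$. By convexity and \eqref{e:drift},
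\[
\E\,\Psi(L(Y_j))-\Psi(L)\ge C^{-1}|L|^{-4}e^{\theta L/7}-Cj\,e^{\theta L/6}\ge0
\]
when $L\le-L_0$, for a suitable constant $L_0$. Observe the walk from any starting time along blocks of these lengths, and stop when it leaves $\mathcal N\cap\{L\le-L_0\}$. Then $\Psi(L(Y_n))$ is a submartingale that is bounded above, so it has a finite limit almost surely. Hence $Y_n\to c$ has probability zero, unless $Y_n=c$ for some $n$. The latter happens for only countably many $\zeta$.
\end{proof}

\section{Open problems and conjectures}

The proofs of Lemmas~\ref{l:limit} and~\ref{l:exp} use little more than an expanding affine base map with the same degree as the fiber polynomials. Lemma~\ref{l:rigid} is more special. Maps that preserve a pencil of lines and act on it as a Latt\`es map can have nonalgebraic attractors \cite{JW}. We expect that finiteness survives.

\begin{conjecture}
An endomorphism of $\PP^2$ that preserves a pencil of lines and acts on it as a Latt\`es map has finitely many physical measures, and their basins have full measure.
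\end{conjecture}

The Desboves family of \cite{BDM} has three parameters, and most of its members preserve no pencil. Numerical experiments there suggest that for some of them the Fermat curve alone attracts almost every point. We have no proof of this, since without a pencil there is no expanding factor to drive the random walk.

\appendix

\section{Calculation of the Lyapunov exponents}\label{s:lyap}

Let $e=1/\sqrt{-3}$. The points $\pm e\in T$ correspond to the flexes of $\cC$ with $xz=0$. So $\rho$ takes the values $1$ and $-1$ there.

\begin{lemma}\label{l:green}
We have $g(h_i)=\frac13\ln2$ and $\max g=g(\pm e)=\frac14\ln3$. If $\rho(s)=-1/\beta$, then
\[
\lambda(\beta)=\ln2-3g(s).
\]
Moreover $\lambda(\beta)<0$ for real $\beta$ with $0<|\beta|\le1$, and $\lambda(\beta)>0$ for $|\beta|\ge3$.
\end{lemma}

\begin{proof}
The function $g$ is even and invariant under rotation by $\omega$. So $h_1,h_2,h_3,\pm e$ are critical points, and by the theorem of Lin and Wang there are no others. For nonzero $\alpha\in\Lambda$ we have $g(\alpha u)=\sum_{\alpha v=0}g(u+v)$. Letting $u\to0$, with $\alpha=2$ and with $\alpha=\sqrt{-3}$, gives the stated values.

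Comparing Laplacians and means, we find
\[
\ln|1+\beta\rho(u)|=\lambda(\beta)+\sum_{j=0}^2g(u-\omega^js)-\sum_{i=1}^3g(u-h_i).
\]
At $u=0$ this is the formula for $\lambda(\beta)$. At $u=\pm e$ the last sum is $g(2e)-g(e)=0$. So $\lambda(\beta)\ge\ln|1\pm\beta|-\frac34\ln3$ for both signs. For $|\beta|\ge3$ one of these bounds is positive.

The line $\operatorname{Re}u=1/2$ is an axis of symmetry of $\Lambda$. Its segment $|\operatorname{Im}u|\le1/(2\sqrt3)$ joins representatives of $e$ and $-e$ through a half period. On this segment $\rho$ is real and has no zero, so it takes every real value of modulus at least $1$. The gradient of $g$ is tangent to the segment and vanishes only at the midpoint and the ends. So $g>\frac13\ln2$ away from the midpoint. This gives $\lambda(\beta)<0$ for real $\beta$ with $0<|\beta|\le1$.
\end{proof}

\section{The polynomial in the fixed fiber}\label{s:P}

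\begin{proof}[Proof of Lemma~\ref{l:P}]
In the variable $w=r^3$, the map $P$ becomes $q(w)=-w(2+w)^3$. On the circle $|w+4/3|=R$, the function $\ln|q|$ is concave in $\operatorname{Re}w$. So its minimum is attained at a real point. For $R>5/3$ this gives
\[
|q(w)|\ge\min\big\{(R-\tfrac43)(R+\tfrac23)^3,\ (R+\tfrac43)(R-\tfrac23)^3\big\}>R+\tfrac43 .
\]
Hence all points outside the disc $\Omega=\{|w+4/3|\le5/3\}$ escape. The critical values of $P$ have $w=27/16\notin\Omega$. Also $\operatorname{Re}w\le1/3$ on $\Omega$.

Let $w$ have a bounded orbit, and put $x=|w|$. Suppose $|1+2w|\le1$. Then $\arg(-w)$ and $3\arg(2+w)$ have opposite signs and modulus at most $\pi/2$, so $\operatorname{Re}q(w)\ge0$. As $q(w)\in\Omega$, we get $x(2-x)^3\le|q(w)|\le1$. So $x<1/6$ or $w=-1$, and $w=-1$ escapes. In particular $|1+2w|>2/3$ in all cases.

We claim that for $w\neq0$
\begin{equation}\label{e:weight}
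|1+2w|\,\big(3+2|q(w)|\big)>3+2|w| .
\end{equation}
If $|1+2w|\le1$, then $x<1/6$ and \eqref{e:weight} follows from $(1-2x)(2-x)^3>4$. If $|1+2w|>1$ and $x\le1$, it follows from $|q(w)|\ge x$. If $x>1$, it suffices that $x(2x-1)|2-x|^3>3-2x$. This is clear for $x\ge3/2$. For $x=1+t$ with $0<t<1/2$, the left hand side is $1-4t^2+2t^3+3t^4-2t^5$, which exceeds $1-2t$.

An orbit that never hits the repelling fixed point $0$ lies outside a fixed neighborhood of $0$ infinitely often. At those times the ratio of the two sides of \eqref{e:weight} is bounded away from $1$, by compactness. Multiplying \eqref{e:weight} along the orbit gives $\prod_{j<n}|1+2w_j|\to\infty$.
\end{proof}

\end{document}
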